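\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper, hmargin={2.7cm,2.7cm},vmargin={3.3cm,3.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,dsfont}
\usepackage[noadjust]{cite}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\muh}{\mu_{\widehat G}}

\title[Exponential frames near the critical density]{An elementary construction of exponential frames near the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
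Bownik and van Velthoven proved that every compact set $\Omega \subseteq \R$ admits an exponential frame of uniform density at most $(1+\ve)|\Omega|$ whose frame bounds, divided by $|\Omega|$, depend only on $\ve$. Their proof rests on the solution of the Kadison--Singer problem. We give a short self-contained proof using only linear algebra, calculus and Parseval's identity. Its main step is a one-page proof of Weaver's conjecture, with a non-optimal exponent, by the second derivative test for an explicit function. The resulting upper frame bound is independent of $\ve$. The extension to locally compact abelian groups is proved as well.
\end{abstract}

\maketitle

\section{Introduction}
Fix a compact set $\Omega \subseteq \R$ of Lebesgue measure $|\Omega|$, and put $e_\lambda(x) = e^{2\pi i \lambda x}$ for $\lambda, x \in \R$. A discrete set $\Lambda \subseteq \R$ generates a \emph{frame} $\{e_\lambda \mathds{1}_\Omega\}_{\lambda \in \Lambda}$ for $L^2(\Omega)$ when $\sum_{\lambda \in \Lambda} |\langle f, e_\lambda \rangle|^2$ lies between two fixed positive multiples of $\|f\|^2$ for all $f \in L^2(\Omega)$. The two factors are the \emph{frame bounds}. We say that $\Lambda$ has \emph{uniform density} $D(\Lambda)$ if
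\[
\lim_{r \to \infty} \frac{\#(\Lambda \cap [x,x+r])}{r} = D(\Lambda) \quad \text{uniformly in } x \in \R.
\]
By a theorem of Landau \cite{landau}, the density of a frame cannot be smaller than $|\Omega|$.

Frames of density close to $|\Omega|$ were constructed in \cite{marzo, nou13, aac}, and frames with both bounds comparable to $|\Omega|$ in \cite{nou16}. Nitzan, Olevskii and Ulanovskii \cite[Section 6.2]{nou13} asked for a frame with both properties, and Bownik and van Velthoven \cite[Theorem 1.1]{bvv} showed that one exists. The purpose of this paper is to give a simpler proof of their theorem, in the following form.

\begin{theorem} \label{thm:line}
For $\ve > 0$, put
\begin{equation} \label{eq:constants}
A(\ve) = \frac{\min\{\ve,1\}^2}{162} \quad \text{and} \quad B = 2 \cdot 10^6 .
\end{equation}
If $\Omega \subseteq \R$ is a compact subset of an interval of length $d > 0$, then some set $\Lambda \subseteq d^{-1}\Z$ of uniform density $D(\Lambda) \leq (1+\ve)|\Omega|$ satisfies
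\[
A(\ve) |\Omega| \|f\|^2 \leq \sum_{\lambda \in \Lambda} |\langle f, e_\lambda \rangle|^2 \leq B |\Omega| \|f\|^2 \quad \text{for all } f \in L^2(\Omega).
\]
\end{theorem}

The lower constant has the same order as in \cite[Theorem 3.1]{bvv}, while the upper constant there grows like $\ve^{-4}$ as $\ve \to 0$. We have not optimized the numerical values.

The proof in \cite{bvv} combines the sparsification theorem of Batson, Spielman and Srivastava \cite{bss} with a theorem of Bownik on scalable frames \cite{bownik}. The latter, like the results of \cite{nou16, bvv2}, builds on the proof of Weaver's conjecture \cite{weaver} by Marcus, Spielman and Srivastava \cite{mss}, which uses interlacing families and real stable polynomials. This is where the depth of Theorem \ref{thm:line} lies. Other proofs of Weaver's conjecture have appeared recently. Those in \cite{ej, kathuria, jss} analyze a potential defined by a semidefinite program, and the one in \cite{as} goes through determinantal small-ball inequalities.

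We use none of these theorems. Weaver's conjecture is needed only to halve a frame repeatedly with summable errors. For this, an error of order $\delta^{1/3}$ for vectors of squared norm $\delta$ serves as well as the optimal order $\delta^{1/2}$. Our main observation is that this weaker estimate has a one-page proof; see Theorem \ref{thm:signs}. Halving then leaves a well-conditioned frame for $\C^n$ with $O(n)$ vectors. We delete further vectors one at a time until at most $(1+\ve)n$ remain. Only the lower frame bound needs attention during the deletion, which is why $B$ does not depend on $\ve$. The passage from $\C^n$ to $L^2(\Omega)$ is the one used in \cite{nou13, nou16, bvv}.

The second main result of \cite{bvv} concerns locally compact abelian (LCA) groups, where Landau's condition is due to Gr\"ochenig, Kutyniok and Seip \cite{gks} and frames of nearly critical density to Agora, Antezana and Cabrelli \cite{aac}. For an element $t$ of such a group $G$, let $e_t$ be the function $\xi \mapsto \xi(t)$ on the dual group $\widehat G$. Beurling density on $G$ is recalled in Section \ref{sec:density}. We recover \cite[Theorem 1.2]{bvv} with the constants \eqref{eq:constants}.

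\begin{theorem} \label{thm:lca}
Suppose that $G$ is a second countable LCA group and that $\mu_G$ and $\muh$ are dual Haar measures on $G$ and $\widehat G$. If $\ve > 0$ and $\Omega \subseteq \widehat G$ is compact, then some set $T \subseteq G$ of uniform Beurling density $D(T) \leq (1+\ve)\muh(\Omega)$ satisfies
\[
A(\ve) \muh(\Omega) \|f\|^2 \leq \sum_{t \in T} |\langle f, e_t \rangle|^2 \leq B \muh(\Omega) \|f\|^2 \quad \text{for all } f \in L^2(\Omega;\muh).
\]
\end{theorem}

The proof follows the one on the line, with intervals replaced by the quasi-dyadic cubes of \cite{aac}. It treats all groups at once and requires no comparison between different notions of density. Its only outside ingredients are standard duality theory and the structure theorem for compactly generated groups.

Section \ref{sec:finite} contains the finite-dimensional arguments. Theorem \ref{thm:line} is deduced in Section \ref{sec:line}, and Theorem \ref{thm:lca} in Section \ref{sec:lca}.

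\subsection*{Notation} Identity matrices are denoted by $\Id$, and $\|\cdot\|$ is the operator norm when applied to a matrix. For Hermitian matrices, $X \leq Y$ and $X < Y$ mean that $Y - X$ is positive semidefinite and positive definite, respectively. Given column vectors $v_j \in \C^n$ and a finite index set $J$, we write $S_J = \sum_{j \in J} v_j v_j^*$.

\section{Revisiting Weaver's conjecture} \label{sec:finite}

\subsection{Choice of signs}
The next theorem implies Weaver's conjecture $\mathrm{KS}_2$. With $O(\delta^{1/2})$ on the right-hand side, it follows from \cite{mss}.

\begin{theorem} \label{thm:signs}
Let $\delta > 0$, and let $\{v_j\}_{j \in J}$ be finitely many vectors in $\C^n$ with $S_J \leq \Id$ and $\|v_j\|^2 \leq \delta$. Then there are signs $\sigma_j \in \{-1,1\}$ such that
\[
\bigg\| \sum_{j \in J} \sigma_j v_j v_j^* \bigg\| \leq 5 \delta^{1/3}.
\]
\end{theorem}

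In the proof, each undecided sign is represented by two real coefficients, one for each end of the spectrum, subject to one inequality. Thus $k$ undecided signs leave $k$ directions in which all of these inequalities are unaffected to first order. A trace estimate shows that our potential has negative curvature in one of these directions.

\begin{proof}
Put $\eta = \frac52 \delta^{1/3}$. If $\eta \geq 1/2$, then any signs will do, so assume that $\eta < 1/2$. Define
\[
\kappa = \frac{6}{\eta} \quad \text{and} \quad \varphi(t) = t - \frac{\eta}{2}(1-t^2).
\]
On $[-1,1]$ we have $\varphi(t) \leq t$, $\varphi' \leq 3/2$ and $\varphi'' = \eta$.

Let $I = J \times \{+,-\}$, and consider the vectors $u_{j,+} = v_j \oplus 0$ and $u_{j,-} = 0 \oplus v_j$ in $\C^{2n}$. The matrices $T_i = u_i u_i^*$ satisfy $\sum_{i \in I} T_i \leq \Id$. For $a \in \R^I$, let
\[
M(a) = 2\eta \Id - \sum_{i \in I} a_i T_i .
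\]
Whenever $M(a) > 0$, put
\[
R(a) = M(a)^{-1}, \qquad r_i(a) = u_i^* R(a) u_i, \qquad g_j(a) = \sum_{i = (j,\pm)} \big( \varphi(a_i) - \kappa\, r_i(a) \big).
\]
Call a pair $(P,a)$, with $P \subseteq J$ and $a \in [-1,1]^I$, \emph{admissible} if
\begin{enumerate}[(i)]
\item $M(a) > 0$;
\item $g_j(a) > 0$ for all $j \in P$;
\item $a_{j,+} = -a_{j,-} \in \{-1,1\}$ for all $j \in J \setminus P$.
\end{enumerate}
The pair given by $P = J$ and $a_i = \eta$ for all $i$ is admissible. Indeed, in this case $M(a) \geq \eta \Id$, and hence $\kappa r_i(a) \leq 6\delta/\eta^2 < \eta/2 < \varphi(\eta)$.

Among all admissible pairs, choose one for which $k = \#P$ is smallest. If $k = 0$, then the signs $\sigma_j = a_{j,+}$ prove the theorem, because the two diagonal blocks of $M(a) > 0$ are $2\eta\Id \mp \sum_j \sigma_j v_j v_j^*$. We suppose that $k \geq 1$ and derive a contradiction. From now on $P$ is fixed, and $I_P = P \times \{+,-\}$.

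\medskip\noindent\textbf{Step 1.} We claim that every admissible pair $(P,a)$ satisfies
\begin{equation} \label{eq:interior}
\sum_{i \in I_P} r_i(a) < \frac{\eta k}{3} \qquad \text{and} \qquad -1 < a_i < 1 \quad \text{for all } i \in I_P.
\end{equation}
For $j \in P$, condition (ii) gives
\[
0 \leq \kappa \big( r_{j,+}(a) + r_{j,-}(a) \big) < a_{j,+} + a_{j,-} \leq 2.
\]
This proves the bound on the sum and shows that $a_{j,\pm} > -1$. If one of $a_{j,\pm}$ were equal to $1$, we could lower the other one to $-1$. This increases $M(a)$, so it decreases $R(a)$ and does not decrease any $g_l(a)$ with $l \neq j$. We could then remove $j$ from $P$, contrary to the minimality of $k$.

\medskip\noindent\textbf{Step 2.} On the set of all $a$ for which $(P,a)$ is admissible, consider the function
\[
\Psi(a) = \tr R(a) - \sum_{j \in P} \log g_j(a).
\]
Since $g_j \leq 2$, on any sublevel set of $\Psi$ the trace of $R(a)$ is bounded and each $g_j(a)$, $j \in P$, is bounded away from zero. As $M(a) \geq (\tr R(a))^{-1} \Id$, conditions (i) and (ii) persist under limits in such a set. The sublevel sets are therefore compact, and $\Psi$ attains its minimum at some point $a$. All quantities below are evaluated at this point. Put
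\[
w_{j,\pm} = \frac{1}{g_j} \quad (j \in P) \qquad \text{and} \qquad W = \Id + \kappa \sum_{i \in I_P} w_i T_i > 0.
\]

Let $h \in \R^{I_P}$, extended by zero to $I$, and let $H = \sum_i h_i T_i$. By \eqref{eq:interior}, the pair $(P,a+th)$ is admissible for small $|t|$. Denote derivatives in $t$ at $t = 0$ by primes. From $R' = RHR$ and $R'' = 2RHRHR$ we obtain
\begin{align}
0 = \Psi' &= \tr(WRHR) - \sum_{i \in I_P} w_i \varphi'(a_i) h_i, \label{eq:first} \\
0 \leq \Psi'' &= Q(h) - \eta \sum_{i \in I_P} w_i h_i^2 + \sum_{j \in P} \Big( \frac{g_j'}{g_j} \Big)^2, \label{eq:second}
\end{align}
where $Q(h) = 2\tr(WRHRHR)$. The quadratic form $Q$ is positive semidefinite, since $W \geq 0$ and $RHRHR = (RH)R(RH)^* \geq 0$.

\medskip\noindent\textbf{Step 3.} Equip $\R^{I_P}$ with the Euclidean norm $\|h\|_w^2 = \sum_i w_i h_i^2$. We estimate the trace of $Q$ with respect to this norm in two ways.

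The $k$ linear equations $g_j' = 0$, $j \in P$, define a subspace of $\R^{I_P}$ of dimension at least $2k - k = k$. On this subspace, \eqref{eq:second} says that $Q(h) \geq \eta \|h\|_w^2$. Since $Q$ is positive semidefinite, its trace is at least $\eta k$.

On the other hand, let $h$ be the $i$-th coordinate vector, so that $H = T_i$ and $\|h\|_w^2 = w_i$. The identity $T_i R T_i = r_i T_i$ and \eqref{eq:first} give
\[
Q(h) = 2 r_i \tr(W R T_i R) = 2 r_i w_i \varphi'(a_i) \leq 3 r_i \|h\|_w^2.
\]
The coordinate vectors are orthogonal, so the trace of $Q$ is at most $3 \sum_{i \in I_P} r_i$. By \eqref{eq:interior}, this is less than $\eta k$, a contradiction.
\end{proof}

The closest earlier arguments are those of Ezeunala and Jiang \cite{ej} and Kathuria \cite{kathuria}. Two ideas are taken from them. Each undecided coordinate carries a reserve that depends on a resolvent, and the curvature of a function such as $\varphi$ is played against the convexity of matrix inversion. In \cite{ej}, the reserve is built into a semidefinite program. One then has to show that its solution depends smoothly on the fractional signs, and to control a coupled linear system for the derivatives of that solution. Here the two coefficients of a vector are independent variables, and $r_i$ enters $g_j$ with a constant factor. This makes $\Psi$ explicit and reduces the second-order analysis to Step 3, at the price of the exponent $1/3$.

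The vectors $v_j \oplus 0$ and $0 \oplus v_j$ appear in \cite{mss}, and the comparison of variables with constraints goes back to Beck and Fiala \cite{bf}. Minimizers of potentials are used for other discrepancy problems in \cite{gk, rs}.

\subsection{Sparsification of finite frames}
We first iterate Theorem \ref{thm:signs}, in the way that the theorem of \cite{mss} is iterated in \cite{nou16}.

\begin{lemma} \label{lem:halving}
Let $v_1, \ldots, v_m \in \C^n$ satisfy $\sum_{j=1}^m v_j v_j^* = \Id$ and $\|v_j\|^2 \leq \delta$. Then there are a set $J \subseteq \{1,\ldots,m\}$ and a number $0 < b < 10^6 \delta$ such that $\frac{b}{2} \Id \leq S_J \leq \frac{3b}{2} \Id$.
\end{lemma}

\begin{proof}
Let $r \geq 0$ be the least integer with $2^r \delta > 10^{-6}$. Starting from $J_0 = \{1,\ldots,m\}$, we choose sets $J_0 \supseteq \cdots \supseteq J_r$ with $\|2^s S_{J_s} - \Id\| \leq 1/2$ for each $s$. Given $J_s$ with $s < r$, apply Theorem \ref{thm:signs} to the vectors $2^{(s-1)/2} v_j$, $j \in J_s$, and let $J_{s+1}$ consist of the indices with sign $+1$. Then
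\[
\| 2^{s+1} S_{J_{s+1}} - 2^s S_{J_s} \| \leq 10\, (2^s \delta)^{1/3}.
\]
Since $2^s \delta \leq 10^{-6}$, the errors made up to this step total at most $\frac{1}{10} \sum_{p \geq 0} 2^{-p/3} < \frac12$, so the induction continues. Take $J = J_r$ and $b = 2^{-r}$.
\end{proof}

The next lemma uses the lower barrier of \cite{bss}, but deletes vectors greedily as in \cite{ab}. Closely related one-sided selection theorems can be found in \cite{nou13, bsu, ko}.

\begin{lemma} \label{lem:deletion}
Let $0 < \ve \leq 1$ and $\beta > 0$. If $\{v_j\}_{j \in J}$ is a family of $N$ nonzero vectors in $\C^n$ with $S_J \geq \beta \Id$, then there is a set $J' \subseteq J$ such that
\[
\#J' \leq (1+\ve) n \quad \text{and} \quad S_{J'} \geq \frac{\ve^2 n}{6N} \beta \Id.
\]
\end{lemma}

\begin{proof}
We may assume that $\beta = 1$. Necessarily $N \geq n$, and if $N \leq (1+\ve)n$ we can take $J' = J$. Otherwise, put $\theta = \ve n/2$ and $\ell_k = \tau (k+1-n-\theta)$, where $\tau$ is determined by $\ell_N = \ve/3$. Note that $\tau \geq \ve/(3N)$. For $S > \ell \Id$, write $\Phi(S,\ell) = \ell \tr (S - \ell\Id)^{-1}$. Call a set $K \subseteq J$ with $k$ elements \emph{good} if
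\[
S_K > \ell_k \Id \quad \text{and} \quad \Phi(S_K, \ell_k) \leq \theta.
\]
The set $J$ is good, because $\Phi(S_J,\ve/3) \leq n\ve/(3-\ve) \leq \theta$. We show that a good set $K$ with $k > (1+\ve)n$ elements has a good subset with $k-1$ elements. This suffices, since a good set $J'$ with $k = \lfloor (1+\ve)n \rfloor$ elements has $\ell_k > \tau\theta \geq \ve^2 n/(6N)$.

Let $S = S_K$, $\ell = \ell_{k-1} > 0$, $Y = (S - \ell\Id)^{-1}$ and $\gamma = \tau \tr(SY^2) > 0$. Every eigenvalue $s$ of $S$ satisfies
\[
\frac{\ell_k}{s - \ell_k} - \frac{\ell}{s - \ell} = \frac{\tau s}{(s-\ell_k)(s-\ell)} \geq \frac{\tau s}{(s-\ell)^2},
\]
and therefore $\Phi(S,\ell) \leq \theta - \gamma$. Moreover,
\[
\sum_{j \in K} (1 - v_j^* Y v_j) = k - n - \Phi(S,\ell) \geq \frac{\ell}{\tau} \qquad \text{and} \qquad \sum_{j \in K} v_j^* Y^2 v_j = \frac{\gamma}{\tau}.
\]
Hence some $j \in K$ satisfies $\gamma (1 - v_j^* Y v_j) \geq \ell\, v_j^* Y^2 v_j > 0$. In particular $v_j^* Y v_j < 1$, so that $S - v_j v_j^* > \ell \Id$. By the Sherman--Morrison formula,
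\[
\Phi(S - v_j v_j^*, \ell) = \Phi(S,\ell) + \frac{\ell\, v_j^* Y^2 v_j}{1 - v_j^* Y v_j} \leq \theta.
\]
Thus $K \setminus \{j\}$ is good.
\end{proof}

Together, the two lemmas give the statement needed for exponential frames. It takes the place of \cite[Lemma 2.5]{bvv}.

\begin{proposition} \label{prop:finite}
Let $v_1, \ldots, v_m \in \C^n$ satisfy $\sum_{j=1}^m v_j v_j^* = \Id$ and $\|v_j\|^2 = n/m$. For each $0 < \ve \leq 1$, there is a set $J \subseteq \{1,\ldots,m\}$ with $\#J \leq (1+\ve)n$ and
\[
\frac{\ve^2}{18} \cdot \frac{n}{m}\, \Id \leq S_J \leq \frac{3}{2} \cdot 10^6 \cdot \frac{n}{m}\, \Id.
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:halving} gives a set $J_1$ with $\frac b2 \Id \leq S_{J_1} \leq \frac{3b}{2}\Id$ and $b < 10^6 n/m$. Taking traces shows that $N = \#J_1 \leq 3bm/2$. Lemma \ref{lem:deletion} with $\beta = b/2$ yields a subset $J \subseteq J_1$ of the required size, with lower bound $\ve^2 n b/(12N) \geq \ve^2 n/(18m)$. The upper bound holds because $S_J \leq S_{J_1}$.
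\end{proof}

\section{Frames of exponentials on the real line} \label{sec:line}
We now apply Proposition \ref{prop:finite} to the rows of a partial Fourier matrix.

\begin{proof}[Proof of Theorem \ref{thm:line}]
We may assume that $\ve \leq 1$. We may also assume that $|\Omega| > 0$, since otherwise $\Lambda = \emptyset$ works. Translating $\Omega$ does not affect frame bounds. Replacing $(\Omega,\Lambda)$ by $(d^{-1}\Omega, d\Lambda)$ divides the measure, the density and the frame bounds by $d$. It is therefore enough to treat $\Omega \subseteq [0,1]$ and $d = 1$.

For $m \in \N$, let $I$ be the set of $k \in \{0,\ldots,m-1\}$ for which $[k/m,(k+1)/m]$ meets $\Omega$, and let $n = \#I$. These intervals cover $\Omega$ and lie within distance $1/m$ of it. As $\Omega$ is compact, we can fix $m$ so large that
\begin{equation} \label{eq:cover}
|\Omega| \leq \frac{n}{m} \leq \Big(1 + \frac{\ve}{3}\Big) |\Omega|.
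\end{equation}
The vectors $v_j = m^{-1/2} (e^{2\pi i jk/m})_{k \in I}$, $j = 1,\ldots,m$, satisfy the hypotheses of Proposition \ref{prop:finite}. Applying it with $\ve/3$ and using \eqref{eq:cover}, we obtain a set $J$ with $\#J \leq (1+\ve/3)n$ and
\begin{equation} \label{eq:SJ}
A(\ve) |\Omega|\, \Id \leq S_J \leq B |\Omega|\, \Id.
\end{equation}
The periodic set $\Lambda = J + m\Z$ has uniform density $\#J/m \leq (1+\ve/3)^2 |\Omega| \leq (1+\ve)|\Omega|$.

Extend $f \in L^2(\Omega)$ by zero, and put $F(x) = (f(x+k/m))_{k \in I} \in \C^n$ for $x \in [0,1/m]$. If $\lambda \in j + m\Z$, then
\[
\langle f, e_\lambda \rangle = \int_0^{1/m} \langle F(x), v_j \rangle \, \overline{\sqrt{m}\, e_\lambda(x)} \, dx.
\]
For each $j$, the functions $\sqrt m\, e_\lambda$, $\lambda \in j + m\Z$, form an orthonormal basis of $L^2(0,1/m)$. Hence
\[
\sum_{\lambda \in \Lambda} |\langle f, e_\lambda \rangle|^2 = \sum_{j \in J} \int_0^{1/m} |\langle F(x), v_j \rangle|^2 \, dx = \int_0^{1/m} \langle S_J F(x), F(x) \rangle \, dx.
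\]
Since $\int_0^{1/m} \|F(x)\|^2 \, dx = \|f\|^2$, the theorem follows from \eqref{eq:SJ}.
\end{proof}

The question in \cite{nou13} was posed for the Paley--Wiener space $\PW_\Omega$ of functions $f \in L^2(\R)$ whose Fourier transform $\widehat f$ vanishes off $\Omega$. Applying Theorem \ref{thm:line} to the complex conjugate of $\widehat f$ gives this version.

\begin{corollary}
The set $\Lambda$ of Theorem \ref{thm:line} satisfies
\[
A(\ve)|\Omega| \|f\|^2 \leq \sum_{\lambda \in \Lambda} |f(\lambda)|^2 \leq B|\Omega| \|f\|^2 \quad \text{for all } f \in \PW_\Omega.
\]
\end{corollary}

\section{Frames of exponentials on locally compact abelian groups} \label{sec:lca}
Throughout this section, $G$ is a second countable LCA group, and both $G$ and $\widehat G$ are written additively. The annihilator in $G$ of a closed subgroup $K \subseteq \widehat G$ is denoted by $K^\perp$. The facts from duality theory that we use can be found in \cite[Sections 23 and 24]{hr}.

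\subsection{Beurling densities} \label{sec:density}
Compact sets $E_p \subseteq G$, $p \in \N$, of positive measure form a \emph{strong F\o lner sequence} if
\begin{equation} \label{eq:folner}
\mu_G\big( (V + E_p) \cap (V + E_p^c) \big) = o\big(\mu_G(E_p)\big) \quad \text{as } p \to \infty
\end{equation}
for every compact $V \subseteq G$. Fix any such sequence. As in \cite{bvv}, a set $T \subseteq G$ has \emph{uniform Beurling density} $D(T)$ if $\#(T \cap (y + E_p))/\mu_G(E_p) \to D(T)$ uniformly in $y \in G$. The following standard computation is all that we need about this notion.

\begin{lemma} \label{lem:density}
Let $C \subseteq \widehat G$ be a Borel set of finite positive measure, and let $Z \subseteq G$ be a countable set such that $\{e_z \mathds{1}_C\}_{z \in Z}$ is an orthogonal basis of $L^2(C)$. Suppose that the sets $z + Q$, $z \in Z$, partition $G$ for some relatively compact Borel set $Q$. Then $Z$ has uniform Beurling density $\muh(C)$.
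\end{lemma}

\begin{proof}
Let $\psi(y) = \langle \mathds{1}_C, e_y \rangle$. For every $y \in G$, the system $\{e_{y+z} \mathds{1}_C\}_{z \in Z}$ is an orthogonal basis of $L^2(C)$, so $\sum_{z \in Z} |\psi(y+z)|^2 = \muh(C)^2$. Integrating over $y \in Q$ and using Plancherel's formula gives $\muh(C) = \mu_G(Q) \muh(C)^2$. Thus $\mu_G(Q) = 1/\muh(C)$.

Let $V$ be a compact set containing $0$ and $Q$, and let $E = y + E_p$. The set $(Z \cap E) + Q$ has measure $\#(Z \cap E)\,\mu_G(Q)$, and its symmetric difference with $E$ is contained in $(V+E) \cap (V+E^c)$. The claim follows from \eqref{eq:folner}.
\end{proof}

\subsection{Quasi-dyadic cubes} \label{sec:cubes}
We use the following structure theorem \cite[Theorem 9.6]{hr}: \emph{every neighborhood of $0$ in a compactly generated LCA group $\Gamma$ contains a compact subgroup $K$ such that $\Gamma/K \cong \R^a \times \T^b \times \Z^c \times F$, where $a,b,c \geq 0$ are integers and $F$ is a finite abelian group.}

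Let $\Omega \subseteq \widehat G$ be compact with $\muh(\Omega) > 0$, and let $0 < \ve \leq 1$. By outer regularity, there is a compact symmetric neighborhood $U$ of $0$ with
\[
\muh(\Omega + U + U + U + U) \leq (1+\ve/3)\, \muh(\Omega).
\]
Let $\Gamma$ be the open subgroup generated by $\Omega \cup U$. Choose $K \subseteq U$ as in the structure theorem, and let $\pi : \Gamma \to \Gamma/K$ be the quotient map. For large $q$, the lattice
\[
L = (2^{-q}\Z)^a \times (2^{-q}\Z/\Z)^b \times \Z^c \times F
\]
in $\Gamma/K$ has its fundamental domain $[0,2^{-q})^{a+b} \times \{0\} \times \{0\}$ inside $\pi(U)$. Let $C \subseteq U + U$ be the preimage of this domain, and let $\Delta = \pi^{-1}(L)$. The distinct translates of $C$ by elements of $\Delta$ partition $\Gamma$. Let $\gamma_1 + C, \ldots, \gamma_n + C$, with $\gamma_i \in \Delta$, be those that meet $\Omega$. Their union $\Omega'$ lies in $\Omega + C - C$. Since $\muh(C) > 0$, there are indeed finitely many of them, and
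\begin{equation} \label{eq:cover2}
\muh(\Omega) \leq \muh(\Omega') = n\, \muh(C) \leq (1+\ve/3)\, \muh(\Omega).
\end{equation}

We have $\Gamma^\perp \subseteq \Delta^\perp \subseteq K^\perp \subseteq G$. Choose sets of representatives $H$ for $\Delta^\perp/\Gamma^\perp$ and $X$ for $G/K^\perp$. Both are countable. For a $K$-invariant Borel set $Y \subseteq \widehat G$, let $L^2_K(Y)$ be the space of $K$-invariant functions in $L^2(Y)$. The $e_x$, $x \in X$, restrict to the distinct characters of the compact group $K$. Fourier expansion along the cosets of $K$ therefore gives an orthogonal decomposition
\begin{equation} \label{eq:decomp}
L^2(Y) = \bigoplus_{x \in X} e_x \cdot L^2_K(Y);
\end{equation}
compare \cite[Lemma 3]{gks}. The $e_h$, $h \in H$, restrict to the distinct characters of the compact group $\Gamma/\Delta$, and so they form an orthogonal basis of $L^2_K(C)$. By \eqref{eq:decomp}, the set $Z = X + H$ yields an orthogonal basis of $L^2(C)$.

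The group $\Delta^\perp/\Gamma^\perp$ is the lattice dual to $L$ in $K^\perp/\Gamma^\perp \cong \widehat{\Gamma/K}$, and it has a relatively compact Borel fundamental domain. The preimage $Q \subseteq K^\perp$ of this domain is relatively compact, because $\Gamma^\perp$ is compact. The sets $z + Q$, $z \in Z$, partition $G$. Hence Lemma \ref{lem:density} gives
\begin{equation} \label{eq:densityZ}
D(Z) = \muh(C).
\end{equation}

\subsection{Construction of the frame}

\begin{proof}[Proof of Theorem \ref{thm:lca}]
As before, we may assume that $\ve \leq 1$ and $\muh(\Omega) > 0$. We keep the notation of Section \ref{sec:cubes}.

Since $L$ is a finitely generated abelian group, it has a subgroup $L_0$ of finite index $m$ modulo which $\pi(\gamma_1), \ldots, \pi(\gamma_n)$ are distinct. Regard the $m$ characters of $L/L_0$ as characters of $\Delta$, and extend them to characters $e_{t_1}, \ldots, e_{t_m}$ of $\widehat G$. The points $t_j$ lie in $K^\perp$ and are distinct modulo $\Delta^\perp$. By the orthogonality relations on $L/L_0$, the vectors
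\[
v_j = m^{-1/2} \big( e_{t_j}(\gamma_i) \big)_{i=1}^n, \quad j = 1,\ldots,m,
\]
satisfy the hypotheses of Proposition \ref{prop:finite}. Applying it with $\ve/3$ and using \eqref{eq:cover2}, we obtain a set $J$ with $\#J \leq (1+\ve/3)n$ and
\begin{equation} \label{eq:SJ2}
A(\ve) \muh(\Omega)\, \Id \leq m\, \muh(C)\, S_J \leq B \muh(\Omega)\, \Id.
\end{equation}
Let $T = \{x + h + t_j : x \in X,\ h \in H,\ j \in J\}$. These sums are pairwise distinct, so $T$ is a disjoint union of $\#J$ translates of $Z$. By \eqref{eq:densityZ} and \eqref{eq:cover2}, it has uniform Beurling density
\[
D(T) = \#J \cdot \muh(C) \leq (1+\ve/3)^2 \muh(\Omega) \leq (1+\ve)\muh(\Omega).
\]

Extend $f \in L^2(\Omega)$ by zero to $\Omega'$. Using \eqref{eq:decomp}, write $f = \sum_{x \in X} e_x f_x$ with $f_x \in L^2_K(\Omega')$, and put $F_x(\xi) = (f_x(\gamma_i + \xi))_{i=1}^n$ for $\xi \in C$. Since $e_{h+t_j}$ is $K$-invariant and $e_h(\gamma_i) = 1$, we have
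\[
\langle f, e_{x+h+t_j} \rangle = \langle f_x, e_{h+t_j} \rangle = \sqrt{m} \int_C \langle F_x(\xi), v_j \rangle \, \overline{e_{h+t_j}(\xi)} \, d\muh(\xi).
\]
For each $j$, the functions $e_{h+t_j}$, $h \in H$, form an orthogonal basis of $L^2_K(C)$ and have squared norm $\muh(C)$. Summing over $h$, $j$ and $x$ gives
\[
\sum_{t \in T} |\langle f, e_t \rangle|^2 = m\, \muh(C) \sum_{x \in X} \int_C \langle S_J F_x(\xi), F_x(\xi) \rangle \, d\muh(\xi).
\]
As $\sum_{x \in X} \int_C \|F_x\|^2 \, d\muh = \|f\|^2$, the frame inequalities follow from \eqref{eq:SJ2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aac} E.~Agora, J.~Antezana, and C.~Cabrelli. Multi-tiling sets, Riesz bases, and sampling near the critical density in LCA groups. \emph{Adv. Math.}, 285:454--477, 2015.

\bibitem{as} E.~Akbas and S.~Sra. Boolean small-ball inequalities for discrepancy theory. arXiv:2609.20785, 2026.

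\bibitem{ab} H.~Avron and C.~Boutsidis. Faster subset selection for matrices and applications. \emph{SIAM J. Matrix Anal. Appl.}, 34:1464--1499, 2013.

\bibitem{bsu} F.~Bartel, M.~Sch\"afer, and T.~Ullrich. Constructive subsampling of finite frames with applications in optimal function recovery. \emph{Appl. Comput. Harmon. Anal.}, 65:209--248, 2023.

\bibitem{bss} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM Rev.}, 56:315--334, 2014.

\bibitem{bf} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3:1--8, 1981.

\bibitem{bownik} M.~Bownik. Selector form of Weaver's conjecture and frame sparsification. arXiv:2405.18235, 2024.

\bibitem{bvv} M.~Bownik and J.~T. van Velthoven. On exponential frames near the critical density. \emph{Adv. Math.}, 467:110180, 2025. arXiv:2411.19562.

\bibitem{bvv2} M.~Bownik and J.~T. van Velthoven. Frame redundancy and Beurling density. arXiv:2509.11887, 2025.

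\bibitem{ej} E.~Ezeunala and H.~Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266, 2026.

\bibitem{gks} K.~Gr\"ochenig, G.~Kutyniok, and K.~Seip. Landau's necessary density conditions for LCA groups. \emph{J. Funct. Anal.}, 255:1831--1850, 2008.

\bibitem{gk} N.~Guillen and V.~A. Kobzar. The Koml\'os conjecture for complex discrepancy. arXiv:2609.15071, 2026.

\bibitem{hr} E.~Hewitt and K.~A. Ross. \emph{Abstract harmonic analysis. Vol. I}. Springer, 1963.

\bibitem{jss} A.~Jadbabaie, A.~Saberi, and S.~Sra. Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855, 2026.

\bibitem{kathuria} T.~Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913, 2026.

\bibitem{ko} I.~Kozyrev and A.~Osinsky. Subset selection for matrices in spectral norm. arXiv:2507.20435, 2025.

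\bibitem{landau} H.~J. Landau. Necessary density conditions for sampling and interpolation of certain entire functions. \emph{Acta Math.}, 117:37--52, 1967.

\bibitem{mss} A.~W. Marcus, D.~A. Spielman, and N.~Srivastava. Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math. (2)}, 182:327--350, 2015.

\bibitem{marzo} J.~Marzo. Riesz basis of exponentials for a union of cubes in $\R^d$. Preprint, 2006.

\bibitem{nou13} S.~Nitzan, A.~Olevskii, and A.~Ulanovskii. A few remarks on sampling of signals with small spectrum. \emph{Proc. Steklov Inst. Math.}, 280:240--247, 2013.

\bibitem{nou16} S.~Nitzan, A.~Olevskii, and A.~Ulanovskii. Exponential frames on unbounded sets. \emph{Proc. Amer. Math. Soc.}, 144:109--118, 2016.

\bibitem{rs} V.~Reis and Z.~Song. Three standard deviations suffice while one does not. arXiv:2609.34471, 2026.

\bibitem{weaver} N.~Weaver. The Kadison--Singer problem in discrepancy theory. \emph{Discrete Math.}, 278:227--239, 2004.

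\end{thebibliography}

\end{document}
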